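\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\GG}{\widehat{G}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\CHur}{\mathrm{CHur}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The stable homology of Hurwitz spaces at the bad primes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

This paper calculates stable homology of Hurwitz spaces
in characteristics that divide the order of the Galois group.
We find exactly the primes at which it differs from the homology of the braid groups.
For the Hurwitz spaces of the Cohen--Lenstra heuristics
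we obtain all stable Betti numbers over every field.

The homology of Hurwitz spaces governs many counting problems over function fields \cite{evw}.
Landesman and Levy \cite{ll} proved that it stabilizes integrally,
and they calculated the stable value after inverting the primes dividing the order of the group.
This leaves the problem of the stable value at those primes.
We attack it with the monoid by means of which Clauwens \cite{clauwens}
calculated the cohomology of the dihedral quandles.

\section{Introduction.}

\subsection{Definition and examples.}

Let $G$ be a finite group and $X$ a conjugacy class which generates $G$.
We fix $x\in X$, and we write $C$ for its centralizer and $G'$ for the commutator subgroup of $G$.
The set $X$ is a quandle under $a*b=a^b=b^{-1}ab$.

\begin{definition}
The braid group on $n$ strands acts on $X^n$ by the moves
$(\dots,a,b,\dots)\mapsto(\dots,b,a^b,\dots)$.
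The \emph{Hurwitz space} $\Hur_n$ is the homotopy orbit space.
The tuples which generate $G$ give a union of components $\CHur_n$.
\end{definition}

Thus $\CHur_n$ classifies the connected pointed $G$-covers of a disc with $n$ branch points
and local monodromy in $X$. Three examples will concern us.
\begin{itemize}
\item
If $X$ is a point then $\Hur_n$ is the classifying space of the braid group.
\item
Let $V$ be an abelian group of odd order, $G=V\rtimes\{\pm1\}$, and $X$ the class of involutions.
This gives the \emph{Cohen--Lenstra spaces} of \cite{evw}.
For $V$ cyclic $X$ is a dihedral quandle.
\item
The transpositions in $S_d$ give the classical spaces of simply branched covers of degree $d$.
\end{itemize}

\subsection{Stable homology.}

Let $B(X)$ be the rack space of \cite{frs}, whose definition is recalled in $\S2$.
We rely on two theorems.
\begin{itemize}
\item
There are constants $I,J$ such that for $n>Ii+J$ appending any $y\in X$ induces an isomorphism
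$H_i(\CHur_n;\ZZ)\to H_i(\CHur_{n+1};\ZZ)$.
This is theorem 1.4.1 of \cite{ll}.
\item
The monoid $\coprod_n\Hur_n$ has classifying space $B(X)$, and the group completion theorem applies to it.
So inverting the elements of $X$ in its homology yields the homology of $\Omega B(X)$.
See $\S5$ of \cite{rw}.
\end{itemize}
Write $\Omega_0$ for the component of the constant loop, and put $\HH=\Omega_0B(X)$.
After appending all elements of $X$ every tuple generates $G$.
Therefore for $n>Ii+J$ every component of $\CHur_n$ has $i$-th homology $H_i(\HH)$.
We call $H_*(\HH)$ the \emph{stable homology}.

If $X$ is a point then $\HH\simeq\Omega^2S^3$.
In general the quandle maps $\{x\}\to X\to\{x\}$ make $\Omega^2S^3$ a retract of $\HH$,
and the retraction corresponds to remembering only the branch points.

\begin{definition}
A prime $p$ is \emph{bad} if $H_*(\HH;\FF_p)\to H_*(\Omega^2S^3;\FF_p)$ is not an isomorphism.
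\end{definition}

\subsection{Known facts.}

\begin{itemize}
\item
By theorem 1.4.2 of \cite{ll} every bad prime divides the order of $G$ modulo its centre.
\item
The group $H_1(\HH)=\pi_2B(X)$ was studied in knot theory \cite{nosaka1}.
Related information in low degree is in \cite{canning},
where the integral Picard groups for simply branched covers of degree at most $5$ are found.
We know of no earlier calculation of $H_*(\HH;\FF_p)$ in all degrees at a bad prime.
\item
In \cite{clauwens} it is observed that a covering space $M$ of $B(X)$ is a topological monoid.
For dihedral quandles of prime order the Hopf algebra $H_*(M;\FF_p)$ is calculated,
by replacing $BG$ with a simply connected space which has the same mod $p$ homology.
\item
Nosaka \cite{nosaka2} recently delooped this monoid and exhibited $B(X)$ as a homotopy fibre.
He determined its local type at primes not dividing the order of a point stabilizer,
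and applied this to quandle homology and to the homotopy groups of $B(X)$.
Spaces like this delooping occur earlier in \cite{brand}, \cite{wiest}
and in the withdrawn preprint \cite{evw2}.
\item
The loop space of the $p$-completion of $BG$ is studied in \cite{levi} and \cite{benson},
where its homology is calculated for a number of small groups.
\end{itemize}

\subsection{A sketch of the new results.\label{sketch}}

We write $P_Y(t)$ for the Poincar\'e series of $H_*(Y;\FF_p)$.
Let $p$ be odd.
An integral power series $P$ with constant term $1$ determines integers $a_k$ by
\begin{equation}\label{ak}
P=\prod_{k\text{ odd}}(1+t^k)^{a_k}\prod_{k\text{ even}}\Bigl(\frac{1-t^{pk}}{1-t^k}\Bigr)^{a_k}.
\end{equation}
We put
\begin{equation}\label{defw}
\WW(P)=\prod_{k\geq3\text{ odd}}\Bigl(\frac1{1-t^{k-1}}\Bigr)^{a_k}
\prod_{k\text{ even}}\Bigl(\frac{1+t^{k-1}}{1-t^{pk-2}}\Bigr)^{a_k}.
\end{equation}
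Note that $\WW(P_1P_2)=\WW(P_1)\WW(P_2)$. We prove the following.
\begin{itemize}
\item
The bad primes are exactly the prime divisors of $|G'|$ (theorem \ref{bad}).
\item
If the rack homology of $X$ has $p$-torsion then the stable mod $p$ Betti numbers grow exponentially,
and the stable homology has $p$-torsion of arbitrarily high order (theorem \ref{growth}).
\item
If $p$ does not divide the order of $x$ then $\HH$ is $p$-locally
$\Omega^2_0L\times\Omega^2_0\Sigma^2(F_+)$.
Here $L$ is the $p$-completion of $BG$ and $F$ is the homotopy fibre of $BC\to L$ (theorem \ref{tame}).
\item
For the Cohen--Lenstra spaces, with $V$ of $p$-rank $r\geq1$, one has
\begin{equation}\label{main}
P_\HH=(1+t)^{-\binom r2}\;
\WW\Bigl(\frac1{\operatorname{Re}\,(1-t-i\sqrt t\,)^{-r}-t}\Bigr)
\end{equation}
(theorem \ref{cl}).
There is a similar formula for simply branched covers of degree $d<2p$.
\end{itemize}
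So the problem is solved with field coefficients for the whole Cohen--Lenstra family.
For an arbitrary group we reduce it to one factor of a product decomposition,
and we do not evaluate that factor.
Nor do we determine the orders of the individual torsion summands.

\subsection{Organization.}

In $\S2$ we deloop the monoid.
In $\S3$ we split $\HH$ integrally and find the bad primes.
A finer splitting at one prime is given in $\S4$.
In $\S5$ we show how to pass from the homology of a loop space to that of a double loop space,
and $\S6$ contains the explicit calculations.
From $\S3$ onward homology has coefficients in $\FF_p$ unless other coefficients are shown,
and `acyclic' means $\FF_p$-acyclic.

\section{The monoid and its delooping.}

In this section $G$ may be infinite.

\subsection{The monoid.}

For a right $G$-set $Y$ the space $B(Y;X)$ consists of the sequences
$(y;t_1,x_1,\dots,t_n,x_n)$ with $y\in Y$, $t_j\in[0,1]$ and $x_j\in X$, subject to two rules.
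A pair $(0,x_j)$ may be deleted.
A pair $(1,x_j)$ may be deleted after $x_j$ has acted on $y$ and on $x_1,\dots,x_{j-1}$.
For $Y$ a point we get $B(X)$, and its homology is the rack homology of $X$.
We take two facts from $\S2$ of \cite{clauwens}.
\begin{itemize}
\item
$M=B(G;X)$ is a topological monoid containing $G$.
The product concatenates two sequences,
after the group element of the second has acted on all entries of the first.
The left action of $G$ is a covering action, and $Y\times_GM=B(Y;X)$.
The paths $f(t,y)=(1;t,y)$ satisfy
\begin{equation}\label{path}
f(0,y)=1,\qquad f(1,y)=y,\qquad f(t,y)\,g=g\,f(t,y^g).
\end{equation}
\item
Up to sign, the shift $(y;x_1,\dots,x_n)\mapsto(y,x_1,\dots,x_n)$ is an isomorphism
from the cellular chain complex of $B(X;X)$ to that of $(B(X),*)$, of degree one.
\end{itemize}

\subsection{The delooping.}

\begin{definition}
Let $A(G)$ be the homotopy pushout of
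\begin{equation}
BG\longleftarrow BC\times S^1\longrightarrow BC\times D^2,
\end{equation}
where the left map is induced by the homomorphism $(z,j)\mapsto zx^j$.
\end{definition}

This space is simply connected, since $x$ normally generates $G$.
The next proposition is essentially known \cite{nosaka2}, \cite{evw2}.
We include a proof because it follows quickly from the two facts above.
We use the cube theorems of \cite{mather}.
The first says that fibrations which agree over the middle term of a homotopy pushout
can be glued without changing the homotopy fibre.
The second says that taking homotopy fibres over a fixed space preserves homotopy pushouts.

\begin{proposition}\label{deloop}
The homotopy fibre of $BG\to A(G)$ is $B(X)$.
Consequently $M\simeq\Omega A(G)$ and $\HH\simeq\Omega^2_0A(G)$.
\end{proposition}

\begin{proof}
Take $BC=(EG\times X)/G$.
The maps $(u,y)\mapsto u$ and $(u,y)\mapsto uy^{-1}$ from $EG\times X$ to $EG$ are equivariant.
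So there is an equivariant homotopy $\gamma(u,y,t)$ from the first to the second.
It induces the attaching map $BC\times S^1\to BG$, for a suitable orientation of $S^1$.

Consider the bundles $E_0=EG\times_GM$ over $BG$ and $E_1=(EG\times X)\times_GM$ over $BC$.
By (\ref{path}) the formula
\begin{equation}
([u,y,m],t)\mapsto[\gamma(u,y,t),f(t,y)m]
\end{equation}
is well defined and takes the value $[u,m]$ at both $t=0$ and $t=1$.
So it defines a map $E_1\times S^1\to E_0$ over the attaching map.
On fibres this is left multiplication by $f(t,y)$, which is homotopic to the identity.
Let $E$ be the homotopy pushout of $E_0\leftarrow E_1\times S^1\to E_1\times D^2$.
By the first cube theorem $E\to A(G)$ has homotopy fibre $M$,
and its homotopy pullback to $BG$ is $E_0\simeq B(X)$.

It remains to show that $E$ is contractible.
Collapsing $EG$ identifies $E$ with the result of attaching $B(X;X)\times D^2$ to $B(X)$ along
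\begin{equation}
((y;t_1,x_1,\dots),t)\mapsto(t,y,t_1,x_1,\dots).
\end{equation}
This kills every $1$-cell of $B(X)$, so $E$ is simply connected by the van Kampen theorem.
The reduced cellular chain complex of $E$ is the mapping cone of the shift, so its homology vanishes.

The last statement follows since $BG$ is aspherical.
\end{proof}

\subsection{A splitting principle.}

\begin{proposition}\label{split}
Let $Y\to B$ be a map to a connected space, with homotopy fibre $F$.
Let $T$ be the homotopy pushout of $B\leftarrow Y\to Y\times S^k$.
Then the retraction $T\to B$ has homotopy fibre $\Sigma^k(F_+)$, and
$\Omega T\simeq\Omega B\times\Omega\Sigma^k(F_+)$.
\end{proposition}

\begin{proof}
By the second cube theorem the fibre is the homotopy pushout of $*\leftarrow F\to F\times S^k$,
which is $\Sigma^k(F_+)$.
A fibration with a section splits after looping.
\end{proof}

\section{The bad primes.}

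\subsection{The integral splitting.}

The space $B(X)$ depends only on the quandle, so we are free to change the group.
Put
\begin{equation}
\GG=\{(g,n)\in G\times\ZZ\mid g\in x^nG'\}\cong G'\rtimes\ZZ.
\end{equation}
Then $X\times\{1\}$ is a conjugacy class which generates $\GG$.
The centralizer of $(x,1)$ is $C_0\times\ZZ$, where $C_0=C\cap G'$
and the second factor is generated by $(x,1)$.

Let $N$ be the homotopy pushout of $B\GG\leftarrow BC_0\times S^1\to BC_0\times D^2$,
where the left map is induced by the inclusion of this centralizer.
Let $\Phi$ be the homotopy fibre of $BC_0\to N$.
The space $N$ is simply connected, and with any coefficients
\begin{equation}\label{excise}
H_*(N,BC_0)\cong H_*(B\GG,BC_0\times S^1).
\end{equation}
It follows that the reduced integral homology groups of $N$ are finite.
Hence so are the homotopy groups of $N$, and the reduced integral homology groups of $\Phi$.
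Since $N$ is simply connected,
$\Phi$ is acyclic if and only if the groups (\ref{excise}) vanish with coefficients in $\FF_p$.

\begin{proposition}\label{integral}
One has $\HH\simeq\Omega^2_0N\times\Omega^2\Sigma^3(\Phi_+)$.
The mod $p$ Betti numbers of $\Phi$ are determined by the rack homology through
\begin{equation}\label{phi}
P_{B(X)}=\frac{1+tP_\Phi}{1-t^2P_\Phi}.
\end{equation}
\end{proposition}

\begin{proof}
The attaching map $BC_0\times S^1\times S^1\to B\GG$ of $A(\GG)$
factors through $BC_0\times S^1$ by the multiplication of $S^1$.
The homotopy pushout of the multiplication and the first projection $S^1\times S^1\to S^1$
is the join $S^1*S^1=S^3$.
Therefore
\begin{equation}
A(\GG)\simeq B\GG\cup_{BC_0\times S^1}(BC_0\times S^3)\simeq N\cup_{BC_0}(BC_0\times S^3),
\end{equation}
where the second step uses that $S^1\to S^3$ factors through a disc.
Propositions \ref{deloop} and \ref{split} give the first statement.

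Let $U$ be the homotopy fibre of $B\GG\to N$.
Taking fibres over $N$ shows that $U\cup_{\Phi\times S^1}(\Phi\times D^2)$ is contractible.
Hence $P_U=1+tP_\Phi$.
The map $B\GG\to A(\GG)$ induces a map $U\to\Sigma^3(\Phi_+)$ of fibres over $N$,
and the homotopy fibre of this map is $B(X)$.
It is null-homotopic, because $B\GG\to A(\GG)$ factors through the section $N\to A(\GG)$.
So $B(X)\simeq U\times\Omega\Sigma^3(\Phi_+)$,
and the homology of the last factor is a tensor algebra with Poincar\'e series $1/(1-t^2P_\Phi)$.
\end{proof}

\begin{remark}
Formula (\ref{phi}) is a topological counterpart of the relation
between rack and quandle homology in \cite{pp}.
Rationally it gives the known Betti numbers $1,1,1,\dots$ of $B(X)$.
So $\Phi$ is acyclic if and only if the rack homology has no $p$-torsion.
\end{remark}

\subsection{Which primes are bad.}

\begin{proposition}\label{chern}
If $\Phi$ and $BC_0$ are both acyclic then $p$ does not divide $|G'|$.
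\end{proposition}

\begin{proof}
By (\ref{excise}) we have $H^j(\GG)=0$ for $j>1$.
Suppose that $G'$ has a subgroup of order $p$.
The total Chern class of the regular representation of $G$ restricts on it to
$(1-\eta^{p-1})^{|G|/p}$, where $\eta$ is a polynomial generator of degree $2$.
This is not $1$, and the restriction factors through $H^*(\GG)$, a contradiction.
\end{proof}

\begin{theorem}\label{bad}
A prime is bad if and only if it divides $|G'|$.
\end{theorem}

\begin{proof}
Since $\Omega^2S^3$ is a retract of $\HH$, the prime $p$ is bad
exactly when these spaces have different mod $p$ Betti numbers.
We have $\Sigma^3(\Phi_+)\simeq S^3\vee\Sigma^3\Phi$,
and its double loop space has $\Omega^2S^3\times\Omega^2\Sigma^3\Phi$ as a retract.
So by proposition \ref{integral} the prime $p$ is not bad
if and only if both $\Phi$ and $\Omega^2_0N$ are acyclic.

Suppose that $p$ does not divide $|G'|$.
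Then $BC_0$ is acyclic and $S^1\to B\GG$ is a homology isomorphism.
By (\ref{excise}) both $N$ and $\Phi$ are acyclic, and then so is $\Omega^2_0N$.

Conversely suppose that $\Phi$ and $\Omega^2_0N$ are acyclic.
The second condition says that $N$ is $p$-locally a $K(\pi,2)$, with $\pi$ a finite $p$-group.
The first says that $H^*(N)\cong H^*(C_0)$,
which is a finitely generated algebra by the Evens--Venkov theorem.
By the calculations of Cartan and Serre $H^*(K(\pi,2))$ is finitely generated only for $\pi=0$.
So $BC_0$ is acyclic, and proposition \ref{chern} applies.
\end{proof}

\subsection{Growth and torsion.}

\begin{theorem}\label{growth}
Suppose that the rack homology of $X$ has $p$-torsion.
This holds for instance if $p$ divides $|G'|$ but not $|C_0|$. Then
$\limsup_j\,(\dim H_j(\HH))^{1/j}>1$,
and $H_*(\HH;\ZZ)$ contains elements of order $p^s$ for every $s$.
\end{theorem}

\begin{proof}
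The hypothesis says that $\Phi$ is not acyclic, and the instance comes from proposition \ref{chern}.
Apply the Hilton--Milnor theorem to $\Sigma(S^2\vee\Sigma^2\Phi)$.
Each basic product which contains the first letter $a$ times and the second $b$ times
gives a factor $\Omega^2\Sigma^2W_{a,b}$ of $\HH$, where $W_{a,b}=\Sigma^{2a+2b-1}\Phi^{\wedge b}$.
This factor has reduced homology in a degree bounded by a constant times $a+b$.
The number of basic products grows exponentially with $a+b$, which proves the first claim.

For the second take $W=W_{1,2}$.
By the K\"unneth theorem $H_*(\Phi\wedge\Phi;\ZZ)$ has $p$-torsion in two consecutive degrees.
So there are a class $\phi\in H^*(W;\ZZ)$ of positive even degree
and a class $v\in H_*(W)$ with $\langle\phi,v\rangle=1$.
The space $\Omega^2\Sigma^2W$ splits stably into pieces $D_k$ \cite{snaith}.
Here $D_k$ is the quotient by $S_k$ of the smash product of $W^{\wedge k}$
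with the ordered configuration space of $k$ points in the plane, given a disjoint base point.
Since $\phi$ has even degree its external $k$-th power is an integral class on $D_k$.
So there is an integral cohomology class on $\Omega^2\Sigma^2W$
which takes the value $1$ on the Pontryagin power $v^k$.
Hence $v^k$ is not the reduction of an integral torsion class,
and it is never a boundary in the Bockstein spectral sequence.

The pages of that spectral sequence are commutative differential algebras.
So $v^{p^j}$ survives to $E^{j+1}$, and we have just seen that it is nonzero there.
But $E^\infty$ vanishes in positive degrees, because $W$ is rationally trivial.
So there is a nonzero differential $d^s$ with $s>j$, and therefore an element of order $p^s$.
\end{proof}

\section{The splitting at one prime.}

In this section $p$ does not divide the order of $x$.
Then $G$ is generated by elements of order prime to $p$, so $H_1(G)=0$.
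The $p$-completion $L$ of $BG$ is therefore simply connected,
its homotopy groups are finite $p$-groups,
and $BG\to L$ is an isomorphism on $\ZZ_{(p)}$-homology (\cite{bk}, chapter VII).
Let $F$ be the homotopy fibre of $BC\to L$.

\subsection{Replacing $BG$ by $L$.}

\begin{theorem}\label{tame}
There is an isomorphism on $\ZZ_{(p)}$-homology
\begin{equation}
\HH\to\Omega^2_0L\times\Omega^2_0\Sigma^2(F_+).
\end{equation}
\end{theorem}

\begin{proof}
The attaching map $BC\times S^1\to BG$ factors through $BC\times B\langle x\rangle$.
The inclusion of $BC$ in this product is a mod $p$ homology isomorphism,
so it induces a bijection on homotopy classes of maps to $L$.
Therefore the composition $BC\times S^1\to L$ is homotopic to one which factors through the projection to $BC$.
It follows that
\begin{equation}
L\cup_{BG}A(G)\simeq L\cup_{BC}(BC\times S^2).
\end{equation}
The map from $A(G)$ to this space is a $\ZZ_{(p)}$-homology isomorphism between simply connected spaces.
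So it remains one after applying $\Omega^2_0$.
Now use propositions \ref{deloop} and \ref{split}.
\end{proof}

\subsection{The second factor.}

Let $p$ be odd.
The homology of $\Omega^2\Sigma^2(F_+)$ is given by theorems 3.1 and 3.2 of \cite{cohen}.
Take a basis of the free restricted graded Lie algebra on $\widetilde H_*(\Sigma(F_+))$.
Form the free graded commutative algebra on a generator of degree $k-1$
for each basis element of degree $k$, and a further generator of degree $pk-2$ whenever $k$ is even.
Then invert the generator of degree $0$.

The restricted enveloping algebra of this Lie algebra is a tensor algebra,
with Poincar\'e series $1/(1-tP_F)$.
So the dimensions of the Lie algebra are the numbers $a_k$ of (\ref{ak}) for this series, and
\begin{equation}\label{second}
P_\HH=P_{\Omega^2_0L}\cdot\WW\Bigl(\frac1{1-tP_F}\Bigr).
\end{equation}

\begin{proposition}\label{twocases}
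If $p$ does not divide $|C|$ then $P_F=P_{\Omega L}$.
If $H_*(C)\to H_*(G)$ is an isomorphism then $P_F=1$.
\end{proposition}

\begin{proof}
In the first case $BC$ is acyclic, so $BC\to L$ is null-homotopic and $F\simeq BC\times\Omega L$.
In the second case $BC\to L$ is a homology isomorphism with simply connected target.
\end{proof}

\section{From single to double loops.}

It remains to calculate the homology of $\Omega^2_0L$.
The next proposition does this from the Pontryagin algebra of $\Omega L$.
We must allow $\pi_2L\neq0$, as this happens for the Cohen--Lenstra spaces as soon as $r\geq2$.

\begin{proposition}\label{double}
Let $p$ be odd, and let $L$ be any simply connected space whose homotopy groups are finite $p$-groups.
Suppose that the algebra $H=H_*(\Omega L)$ is generated in degrees less than $2p$.
Then
\begin{equation}
P_{\Omega^2_0L}=(1+t)^{-a_1}\,\WW(P_{\Omega L}),\qquad\text{where }a_1=\dim H_2(L).
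\end{equation}
\end{proposition}

The proof occupies this section.
We write $Y$ for a topological group equivalent to $\Omega L$, and $\pi=\pi_1Y$.

\subsection{The primitive elements.}

The dual of the $p$-th power map on $H^*(Y)$ is an algebra endomorphism of $H$
which vanishes in all degrees not divisible by $2p$.
It kills the generators, so all $p$-th powers of classes of positive degree in $H^*(Y)$ vanish.
By proposition 4.20 and theorem 6.11 of \cite{mm} the Hopf algebra $H$ is primitively generated,
and it is the restricted enveloping algebra of its Lie algebra $\lie$ of primitives.
We draw two conclusions.
\begin{itemize}
\item
Choose a basis of $\lie$.
As a coalgebra $H$ is the tensor product of a factor $\Lambda(y)$ for each odd basis element
and a factor $\FF_p[y]/(y^p)$ for each even one.
So $\dim\lie_k$ is the number $a_k$ which (\ref{ak}) associates to $P_Y$.
\item
As a restricted Lie algebra $\lie$ is generated in degrees less than $2p$.
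So an element of $\lie$ whose degree exceeds $2p$ and is prime to $p$ is a sum of brackets.
\end{itemize}

Call a class in $H$ a \emph{suspension} if it is in the image of the reduced homology of $\Sigma\Omega Y$
under the evaluation map.

\begin{proposition}\label{ideal}
If $a,b\in\lie$ and one of them is a suspension then $[a,b]$ is a suspension.
\end{proposition}

\begin{proof}
Say that $a$ is a suspension.
The commutator map $Y\wedge Y\to Y$ sends $a\otimes b$ to $[a,b]$, since $a$ and $b$ are primitive.
So $[a,b]$ comes from $\Sigma(\Omega Y\wedge Y)$.
Every map from a suspended space to $Y$ factors through $\Sigma\Omega Y$.
\end{proof}

\subsection{The spectral sequence.}

Consider the Eilenberg--Moore spectral sequence
\begin{equation}
E^2=\operatorname{Cotor}^H(\FF_p,\F F_p)\Longrightarrow H_*(\Omega Y).
\end{equation}
By \cite{dwyer} it converges strongly provided that $\pi$ acts nilpotently on each $H_j(\Omega Y)$.
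This is so because $\pi$ is a finite $p$-group and $H_j(\Omega Y)$ is a finite $\FF_p$-vector space.
It is the homology spectral sequence of a cosimplicial group with terms $Y^n$,
so the external pairing \cite{bousfield} makes it a spectral sequence of Hopf algebras.

`Degree' will mean total degree, and `filtration' will mean length in the cobar construction.
So $d^s$ lowers the degree by $1$ and raises the filtration by $s$.
The permanent cycles of filtration $1$ are the suspensions, by the edge homomorphism.

By the coalgebra structure of $H$, the algebra $E^2$ is free graded commutative
on the following primitive generators.
\begin{itemize}
\item
For each basis element $y\in\lie_k$ there is $\sigma y$, of filtration $1$ and degree $k-1$.
\item
If $k$ is even there is also $\tau y$, of filtration $2$ and degree $pk-2$.
\end{itemize}
Write $E^2=B^2\otimes Q$, where $B^2=\operatorname{Sym}(\sigma\lie_1)\otimes\Lambda(\sigma\lie_2)$
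and $Q$ is generated by the other generators.
These have degree at least $2$.

We first describe the effect of the differentials on $\sigma\lie_2$, which take values in degree $0$.
They turn $B^2$ into Hopf algebras of the form
\begin{equation}\label{bs}
B^s=\Lambda(K^s)\otimes\bigotimes_{j=1}^{a_1}\FF_p[w_j]/(w_j^{q_j}).
\end{equation}
Here the $w_j$ are a basis of $\sigma\lie_1$, and each $q_j$ is either $\infty$ or a power of $p$ not exceeding $s$.
The codimension of $K^s\subset\sigma\lie_2$ is the number of finite $q_j$.
Indeed $d^s$ maps $K^s$ to primitives of degree $0$ and filtration $s+1$.
These exist only if $s+1$ is a power of $p$,
and then they are the $(s+1)$-th powers of linear forms in the $w_j$ with $q_j=\infty$.
After a change of bases the K\"unneth theorem shows that the homology has the form (\ref{bs}) again.

\begin{proposition}\label{collapse}
The generators of $Q$ are permanent cycles.
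\end{proposition}

\begin{proof}
Suppose not. Choose a generator $g$ of $Q$ with $d^sg\neq0$,
with its degree $m$ as small as possible, and subject to this with $s$ as small as possible.
By the Leibniz rule and the K\"unneth theorem $E^s$ agrees with $B^s\otimes Q$ in degrees less than $m$.

Now $d^sg$ is primitive, of degree $m-1>0$ and of filtration at least $3$.
The primitives of positive degree in $B^s\otimes Q$ are spanned by $K^s$, the generators of $Q$,
and the iterated $p$-th powers of the even generators of $Q$.
Only the last have filtration greater than $2$.
So $m-1$ is a positive multiple of $2p$.

In particular $g$ is odd, so $g=\sigma y$ with $y\in\lie_{m+1}$.
The number $m+1$ is prime to $p$ and at least $2p+2$.
So $y$ is a sum of brackets $[a,b]$.
In each of them one entry, say $a$, has degree between $3$ and $m$.
By the minimality of $m$ the element $\sigma a$ is a permanent cycle, so $a$ is a suspension.
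By proposition \ref{ideal} the class $y$ is a suspension too.
Thus $g$ is a permanent cycle, a contradiction.
\end{proof}

It follows that $E^\infty=B^\infty\otimes Q$.
Its part of degree $0$ has dimension $|\pi|$.
So all $q_j$ are finite in the end, and $K^\infty$ has dimension $a_2-a_1$.
The Poincar\'e series of $E^\infty$ is therefore $|\pi|\,(1+t)^{-a_1}\WW(P_Y)$.
Since $\Omega Y$ consists of $|\pi|$ copies of $\Omega^2_0L$, this proves proposition \ref{double}.

\section{Explicit calculations.}

\subsection{Groups with scalar fusion.}

Let $p$ be odd and prime to the order of $x$.
Assume that a Sylow $p$-subgroup $S$ of $G$ is abelian of rank $r\geq1$,
and that its normalizer acts on it by power maps.
The latter is automatic if $S$ is cyclic.
The automorphisms which occur form a group whose order $e$ divides $p-1$.
Define polynomials $u_k(t)$ by
\begin{equation}
\sum_{k\geq0}u_k(t)z^k=\Bigl(\frac{1+zt}{1-zt^2}\Bigr)^r.
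\end{equation}

\begin{proposition}\label{koszul}
One has $e\geq2$, the algebra $H_*(\Omega L)$ is generated in degrees at most $2e-1$, and
\begin{equation}\label{pl}
\frac1{P_{\Omega L}}=\sum_{j\geq0}(-t)^{-j}u_{ej}(t).
\end{equation}
\end{proposition}

\begin{proof}
The algebra $H^*(S)$ is exterior on $r$ classes of degree $1$
tensored with polynomial on $r$ classes of degree $2$.
Give all these classes weight $1$, so that the part of weight $k$ has Poincar\'e series $u_k$.
Since $S$ is abelian, $R=H^*(L)=H^*(G)$ is the ring of invariants of the normalizer \cite{swan}.
This is the sum of the parts whose weight is divisible by $e$.
We have $e\geq2$ because $H^1(G)=0$.

So $R$ is a Veronese subalgebra of a Koszul algebra, and is therefore Koszul (\cite{quadratic}, chapter 3).
Thus $\operatorname{Ext}_R(\FF_p,\FF_p)$ is generated by $\operatorname{Ext}^1$,
which is dual to the part of weight $e$.
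Filtering the Adams cobar construction by length gives a spectral sequence of algebras
from $\operatorname{Ext}_R(\FF_p,\FF_p)$ to $H_*(\Omega L)$.
In it $\operatorname{Ext}^1$ lies in total degrees from $e-1$ to $2e-1$,
so $\operatorname{Ext}^j$ lies in total degrees at least $j(e-1)$.
A differential on $\operatorname{Ext}^1$ would land in filtration at least $3$
and in total degree at most $2e-2<3(e-1)$.
So the spectral sequence collapses, and the claim about generators follows.

Let $\epsilon_j(t)$ be the Poincar\'e series of $\operatorname{Ext}^j$ with respect to the degree in $R$.
Since $R$ is Koszul we have
\begin{equation}
\Bigl(\sum_j\epsilon_j(t)(-w)^j\Bigr)\Bigl(\sum_ju_{ej}(t)w^j\Bigr)=1.
\end{equation}
Putting $w=-1/t$ turns the first factor into $P_{\Omega L}$.
\end{proof}

\begin{theorem}\label{scalar}
Under the assumptions of this subsection
\begin{equation}
P_\HH=(1+t)^{-a_1}\,\WW\Bigl(\frac{P_{\Omega L}}{1-tP_F}\Bigr),
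\end{equation}
where $P_{\Omega L}$ is given by (\ref{pl}), and where $a_1=\binom r2$ if $e=2$ and $a_1=0$ if $e>2$.
\end{theorem}

\begin{proof}
Proposition \ref{double} applies since $2e-1<2p$.
The value of $a_1=\dim H^2(L)$ is read off from the description of $R$.
Now use (\ref{second}).
\end{proof}

\subsection{The Cohen--Lenstra spaces.}

\begin{theorem}\label{cl}
Let $V$ be an abelian group of odd order, $G=V\rtimes\{\pm1\}$, and $X$ the class of involutions.
If $p$ does not divide $|V|$, in particular if $p=2$,
then the stable mod $p$ homology is that of the braid groups.
If $V$ has $p$-rank $r\geq1$ then the stable mod $p$ Betti numbers are given by (\ref{main}).
In that case they grow exponentially,
and the stable integral homology has $p$-torsion of arbitrarily high order.
\end{theorem}

\begin{proof}
Here $G'=V$ and $C_0=1$, so the first and last statements are theorems \ref{bad} and \ref{growth}.
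For the formula we use theorem \ref{scalar} with $e=2$.
Substituting $z=i/\sqrt t$ turns (\ref{pl}) into
\begin{equation}
\frac1{P_{\Omega L}}=\operatorname{Re}\Bigl(\frac{1+i\sqrt t}{1-it\sqrt t}\Bigr)^r
=\operatorname{Re}\,(1-t-i\sqrt t\,)^{-r}.
\end{equation}
Since $|C|=2$, proposition \ref{twocases} gives $P_F=P_{\Omega L}$.
So the argument of $\WW$ is the reciprocal of $1/P_{\Omega L}-t$.
\end{proof}

\begin{remark}
For $r=1$ the argument of $\WW$ is
\begin{equation}
\frac{1-t+t^2}{1-2t+t^2-t^3}=1+t+2t^2+4t^3+7t^4+12t^5+21t^6+\dots
\end{equation}
This is the Poincar\'e series of the monoid $M$, in agreement with the basis found in \cite{clauwens}.
The first stable Betti numbers are as follows.
\begin{equation*}
\begin{array}{l|cccccc}
\text{degree}&0&1&2&3&4&5\\ \hline
r=1,\ p=3&1&2&3&6&14&29\\
\text{braid groups},\ p=3&1&1&0&0&1&2\\
r=1,\ p\geq5&1&2&3&6&12&23\\
\text{braid groups},\ p\geq5&1&1&0&0&0&0
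\end{array}
\end{equation*}
\end{remark}

\subsection{Simply branched covers.}

\begin{theorem}
Let $X$ be the class of transpositions in $S_d$, with $d\geq3$.
The bad primes are the prime divisors of $d!/2$.
Let $p\leq d$ be an odd prime, and put $P=(1+t^{2p-3})/(1-t^{2p-4})$.
\begin{itemize}
\item
If $d\not\equiv0,1\pmod p$ then $H_*(\HH)\cong H_*(\Omega^2S^3)\otimes H_*(\Omega^2_0L)$.
\item
If $d=p$ or $d=p+1$ then $P_\HH=\WW\bigl(P/(1-tP)\bigr)$.
\item
If $p+2\leq d<2p$ then $P_\HH=\WW\bigl(P/(1-t)\bigr)$.
\end{itemize}
\end{theorem}

\begin{proof}
The first statement is theorem \ref{bad}.
We have $C=S_2\times S_{d-2}$.
The map $H_*(S_{n-1})\to H_*(S_n)$ is injective \cite{nakaoka},
and by transfer it is surjective if $p$ does not divide $n$.
So for $d\not\equiv0,1\pmod p$ the space $F$ is acyclic, and theorem \ref{tame} gives the first item.

If $d<2p$ then theorem \ref{scalar} applies with $r=1$ and $e=p-1$.
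Here $u_k=t^{2k-1}+t^{2k}$ for $k>0$, and (\ref{pl}) sums to $P_{\Omega L}=P$.
By proposition \ref{twocases} we have $P_F=P$ for $d\leq p+1$ and $P_F=1$ for $d\geq p+2$.
\end{proof}

In particular the stable Betti numbers for covers of degree $3$, $4$ and $5$
are now determined in every odd characteristic.

\end{document}
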